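\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[On consecutive vanishing moments]{On consecutive vanishing moments of Laurent polynomials in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we estimate how many consecutive moments $\int_\gamma f^kg\,\omega$ can vanish, where $f,g$ are arbitrary complex Laurent polynomials in $d$ variables, $\omega$ is the invariant form on $(\C^*)^d$, and $\gamma$ is a product of curves. Suppose that the Newton polytope of $f$ contains the origin and has normalized volume $V$. We show that, with at most $V(V-1)/2$ exceptions, any $V$ consecutive powers of $f$ include one whose constant term is not zero. The length $V$ is optimal. In particular, such a power $f^k$ exists with $1\leq k\leq V(V+1)/2$, which makes the theorem of Duistermaat and van der Kallen effective in every dimension. We also give a polynomial bound for the Bautin index of the moment problem in any number of variables. Finally, using iterations of rational functions, we prove the sharp bound conjectured by Sturmfels for Laurent polynomials in one variable having a pole of order at most two.
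\end{abstract}

\maketitle

\section{Introduction}
Let $f,g$ be Laurent polynomials in $z_1,\dots,z_d$, and let $\gamma=\gamma_1\times\dots\times\gamma_d$ be a product of curves in $\C^*$, closed or not. This paper is concerned with the moments
\begin{equation}\label{mom}
m_k=\int_\gamma f^kg\,\omega,\qquad \omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d},\qquad k\geq 0,
\end{equation}
and with the following question: how many of them must vanish before we can conclude that all of them do?

For $d=1$ the question comes from the center problem for the Abel equation $y'=p(z)y^2+q(z)y^3$. Vanishing of moments is the infinitesimal center condition, and the number of moments to be checked, called the Bautin index, is the first order counterpart of the maximal order of a focus (see \cite{bry}, \cite{bb}). For polynomials on a segment, the solutions of the system $m_k=0$ were described in \cite{pm}. In that case the index was estimated by Kisunko \cite{kis} in generic position, and by Batenkov and Binyamini \cite{bb} in general. For Laurent polynomials $L,M$ on the circle, Pakovich \cite[Theorem 7.1]{pa} showed that the equalities $\int_{S^1}L^k\,dM=0$ need to be checked only for $k\leq (N(L)-1)\deg M+1$. Here $N(L)$ is the length of an orbit of the monodromy group of $L$, and it can be exponential in $\deg L$.

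A second source of the question is the theorem of Duistermaat and van der Kallen \cite{dk}. Write $\CT$ for the constant term. The theorem states that if the Newton polytope of $f$ contains the origin, then $\CT f^k\neq 0$ for infinitely many $k$. It is the abelian case of the Mathieu conjecture \cite{mat}, which is now known to fail for $SU(2)$ \cite{lo}. It is also an ingredient of the proof of the Gaussian moments conjecture in two variables \cite{wi}. The theorem does not say where the first non-zero constant term occurs. For $f=c_{-m}z^{-m}+\dots+c_nz^n$ with $c_{-m}c_n\neq0$, Sturmfels conjectured that it occurs for some $k$ with $1\leq k\leq m+n$ (see \cite{esv}). For $d\geq 2$ we know of no earlier explicit bound.

Our main result gives such a bound for all $f$ and all $d$. Let $V$ be the normalized volume of the Newton polytope of $f$, and suppose that this polytope contains the origin. Then {\it there are at most $\binom V2$ numbers $k$ such that}
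\begin{equation}\label{win}
\CT f^k=\CT f^{k+1}=\dots=\CT f^{k+V-1}=0 .
\end{equation}
In particular, {\it among any $\binom{V+1}{2}$ consecutive powers of $f$ there is one with non-zero constant term} (Theorem \ref{dvdk}). The length $V$ in \eqref{win} cannot be reduced, since there are $f$ for which $\CT f^k\neq0$ only when $V$ divides $k$. We prove a similar statement for the general moments \eqref{mom}, and it bounds the Bautin index by a polynomial in the degrees of $f$ and $g$ (Theorem \ref{main}).

For $d=1$ we have $V=m+n$, and the conjecture of Sturmfels says that $k=1$ is not one of the exceptional numbers in \eqref{win}. We prove this only for $\min(m,n)\leq2$. The case $\min(m,n)\geq3$ is not settled here.

Like \cite{kis} and \cite{bb}, we apply the Fuchs relation to a differential equation satisfied by the generating function $F(t)$ of the moments. This method of estimating multiplicities is classical (see \cite{bebe}). The difficulty for $d\geq2$ is that a polynomial with many vanishing moments may be arbitrarily degenerate. It may have non-isolated critical points and singularities at infinity, and then the usual descriptions of the singular points and exponents of the equation do not apply. The main work of the paper consists in obtaining estimates for them which hold for every $f$.

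The plan of the paper is the following. In the second section we show that $F(t)$ has at most $V$ singular points, counted with suitable multiplicities. We obtain this by specialization from the generic case, carried out for the exponential generating function.

In the third section we bound the exponents of $F(t)$. For $g=1$ we estimate the integral of $|\omega|$ over a semialgebraic cycle, by an argument of the kind used for areas of amoebas \cite{pr}. The case of arbitrary $g$ is reduced to this one by deforming $f$.

In the fourth section we use these data to bound all long gaps in the sequence of moments simultaneously.

In the fifth section we deduce the main theorems. As corollaries, we show that the equality of two sequences of constant terms, or the validity of a guessed recurrence, can be verified on an explicit number of initial terms. We also replace the bound of \cite{pa} by one which is quadratic in $\deg L$.

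Finally, in the sixth section we prove the conjecture of Sturmfels for $\min(m,n)\leq2$. The proof rests on the theorem of Fatou about parabolic fixed points. Dynamics was used earlier to count solutions of equations, for example in \cite{ks}.

\section{Singular points of $F(t)$}
\subsection{Definition of the function $F(t)$}\label{def}
Set $T=(\C^*)^d$ and $\theta_i=z_i\,\partial/\partial z_i$. The curves $\gamma_i$ are assumed to be oriented and piecewise smooth. Denote by $E\subset T$ the union of the hypersurfaces $z_i=a$, where $\gamma_i$ is non-closed and $a$ is one of its end points. Thus $\partial\gamma\subset E$.

Fix a lattice polytope $\Delta\subset\R^d$ containing the origin in its interior. We assume that the support of $f$ lies in $\Delta$, and impose no other condition on $f$. The normalized volume $\Vol$ of an $n$-dimensional lattice polytope in $\R^n$ is $n!$ times its Euclidean volume, and the normalized volume of a point is $1$. Set
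\begin{equation}\label{vol}
V=V(\Delta,\gamma)=\sum_I2^{|I|}\Vol(\pi_I\Delta),
\end{equation}
where $I$ runs over all sets of indices of non-closed curves, including the empty set, and $\pi_I$ is the projection omitting the coordinates from $I$. Clearly $V\geq2$. If all $\gamma_i$ are closed, then $V=\Vol\Delta$.

The generating function of the moments is
$$F(t)=\sum_{k\geq0}\frac{m_k}{t^{k+1}}=\int_\gamma\frac{g\,\omega}{t-f},$$
where $|t|$ is large. We will use the following standard facts.

\smallskip
(A) A morphism of complex algebraic varieties, considered together with a closed subvariety of its source, is a locally trivial fibration of pairs over a dense Zariski open subset of its target \cite{ve}. Empty fibers are allowed. In particular, $f\colon(T,E)\to\C$ is locally trivial outside a finite set, whose points are called bifurcation values.

(B) Consider a one-parameter algebraic family of smooth varieties with normal crossing divisors, and a regular form of top degree depending algebraically on the parameter $\tau$. The integral of this form over a continuously varying relative cycle is called a period. Near $\tau=0$ a period is a finite sum
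\begin{equation}\label{exp}
\sum_{\alpha,j}\tau^\alpha(\log\tau)^jh_{\alpha,j}(\tau),\qquad\alpha\in\Q,
\end{equation}
with holomorphic $h_{\alpha,j}$. This is the content of the regularity and monodromy theorems \cite{de}, \cite{ka}. The relative case follows from the absolute one by the exact sequences of the strata.
\smallskip

By (A), the cycle $\gamma$ can be carried along any path which avoids the bifurcation values, as a class in $H_d(T\setminus f^{-1}(t),E)$. Denote by $H$ the complex linear span of the classes obtained in this way. Then the linear span $U$ of all analytic continuations of $F(t)$ consists of the functions
\begin{equation}\label{per}
y(t)=\int_\Gamma\frac{g\,\omega}{t-f},\qquad\Gamma\in H .
\end{equation}

Near a point $c\in\C\cup\{\infty\}$ we use the coordinate $\tau=t-c$, or $\tau=1/t$ if $c=\infty$. For a function $y$ of the form \eqref{exp}, we denote by $v_c(y)$ the smallest exponent of $\tau$ which occurs in its expansion, and we set $v_c(0)=\infty$. For $c\in\C$, let $\mu_c$ be the codimension in $U$ of the subspace of functions holomorphic at $c$. Since $U$ is invariant under monodromy, $\mu_c$ does not depend on the path along which $c$ is approached.

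\subsection{A differential equation of small degree}
We will need the next lemma also for a polynomial $f$ depending on a parameter.

\begin{lemma}\label{ode}
Let $f$ be a Laurent polynomial with support in $\Delta$, whose coefficients are polynomials in $\eps$, and let $g$ be any Laurent polynomial. Then $F$ is annihilated by a non-zero differential operator in $t$, whose coefficients belong to $\C[\eps,t]$ and have degree at most $V$ in $t$.
\end{lemma}

\begin{proof}
By a face of $\gamma$ we mean a product obtained by replacing each $\gamma_i$, $i\in I$, by one of its end points. There are $2^{|I|}$ faces for each set $I$ in \eqref{vol}, and each face lies in a torus of dimension $d-|I|$.

Take a generic Laurent polynomial $f_1$ with support in $\Delta$. Its restriction to each of these tori has Newton polytope $\pi_I\Delta$ and is non-degenerate in the sense of Kouchnirenko. Since this condition is Zariski open, it holds also for $\tilde f=f+\delta f_1$ over the field $K=\C(\eps,\delta)$. For a face $\gamma'$ and a Laurent polynomial $h$ over $K$, set
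$$J_{\gamma'}(h)=\int_{\gamma'}h\,e^{s\tilde f}\omega'\in K[[s]],$$
where $\omega'$ is the invariant form of the corresponding torus. Let us show that all these series span a space of dimension at most $V$ over $K(s)$.

Consider first $\gamma'=\gamma$, and filter Laurent polynomials by the degree
$$\deg z^u=\min\{\lambda\geq0:\ u\in\lambda\Delta\}.$$
By the theorem of Kouchnirenko (\cite[\S4]{ko}, see also \cite[\S2]{as}), the leading forms of $\theta_1\tilde f,\dots,\theta_d\tilde f$ generate an ideal of codimension $\Vol\Delta$ in the associated graded ring. Hence there are $\Vol\Delta$ monomials such that, up to a linear combination of them and terms of smaller degree, any $h$ equals $\sum_ih_i\theta_i\tilde f$ with $\deg h_i\leq\deg h-1$. Integration by parts gives
$$s\,J_\gamma(h_i\theta_i\tilde f)=-J_\gamma(\theta_ih_i)+\dots,$$
where the dots stand for integrals over proper faces, and $\deg\theta_ih_i\leq\deg h_i$. By induction on $\deg h$, the series $J_\gamma(h)$ span a space of dimension at most $\Vol\Delta$ modulo the integrals over proper faces. The same argument applies to every face, and summation over the faces gives the bound $V$.

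The derivatives of $J_\gamma(g)$ in $s$ are the series $J_\gamma(g\tilde f^j)$. Therefore, the derivatives of orders $0,\dots,V$ satisfy a non-trivial linear relation over $\C[\eps,\delta,s]$. We may assume that not all its coefficients are divisible by $\delta$. Setting $\delta=0$, we obtain a non-trivial relation
$$\sum_{j=0}^Vp_j(\eps,s)\,J^{(j)}(s)=0,\qquad J(s)=\sum_{k\geq0}m_k\frac{s^k}{k!}.$$
The formal Laplace transform $s^k/k!\mapsto t^{-k-1}$ sends $J$ to $F$, $sJ$ to $-F'$, and $J'$ to $tF-m_0$. Thus $\sum_jp_j(\eps,-\partial_t)(t^jF)$ is a polynomial in $t$ of degree less than $V$, and the operator $\partial_t^V\sum_jp_j(\eps,-\partial_t)\,t^j$ is as required.
\end{proof}

\begin{proposition}\label{mu}
The inequality $\sum_{c\in\C}\mu_c\leq V$ holds.
\end{proposition}

\begin{proof}
The space $U$ is contained in the solution space of the operator from Lemma \ref{ode}. By the theorem of Perron (see \cite[\S1]{ma}), if the leading coefficient of an operator has a zero of order $\nu$ at $c$, then the solutions holomorphic at $c$ have codimension at most $\nu$ among all solutions. So $\mu_c\leq\nu$. It remains to observe that the leading coefficient has degree at most $V$.
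\end{proof}

\section{Growth of $F(t)$ near its singular points}
\subsection{Logarithmic volume of cycles}
The following estimate does not involve $f$. This is the reason why degenerations of $f$ do not affect our bounds.

\begin{lemma}\label{log}
Let $X_\tau\subset T$, $0<\tau\leq\tau_1$, be a semialgebraic family of compact sets of real dimension at most $d$. Then $\int_{X_\tau}|\omega|=O(|\log\tau|^d)$ as $\tau\to0$.
\end{lemma}

\begin{proof}
The maximum of $|z_i|^{\pm1}$ on $X_\tau$ is a semialgebraic function of $\tau$. So it does not exceed $\tau^{-A}$ for some $A>0$ and all small $\tau$.

Since $dz_i/z_i=d\log|z_i|+\sqrt{-1}\,d\arg z_i$, it is enough to estimate the integrals of the $2^d$ densities $|d\xi_1\wedge\dots\wedge d\xi_d|$, where each $\xi_i$ is either $\log|z_i|$ or $\arg z_i\in\R/2\pi\Z$. The fibers of the maps $\xi=(\xi_1,\dots,\xi_d)$ on the sets $X_\tau$ form a semialgebraic family. Hence the finite fibers have at most $B$ points, where $B$ does not depend on $\tau$. Furthermore, almost all fibers are finite, since $\dim X_\tau\leq d$. By the area formula, the integral is at most $B$ times the volume of $\xi(X_\tau)$, and this volume is at most $(2\pi+2A|\log\tau|)^d$.
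\end{proof}

Fix $c\in\C\cup\{\infty\}$, and regard $t$ as a function of the local coordinate $\tau$ at $c$. Set $\sigma=1$ if $c$ is finite, and $\sigma=-1$ if $c=\infty$.

\begin{lemma}\label{growth}
Let $f_\tau$ be a Laurent polynomial whose coefficients are polynomials in $\tau$. Suppose that for some $\delta>0$ and all small $\tau>0$ the disk $|w-t|\leq2\delta\tau^\sigma$ contains no bifurcation values of $f_\tau$. Then any period
$$y=\int_{\Gamma_\tau}\frac{\omega}{t-f_\tau},\qquad\Gamma_\tau\in H_d(T\setminus f_\tau^{-1}(t),E),$$
satisfies $v_c(y)\geq-\sigma$.
\end{lemma}

\begin{proof}
Set $Y_\tau=\{z\in T:\ |f_\tau(z)-t|\geq\delta\tau^\sigma\}$. Since $f_\tau$ is a trivial fibration of pairs over the disk, the pair $(Y_\tau,Y_\tau\cap E)$ is a deformation retract of $(T\setminus f_\tau^{-1}(t),E\setminus f_\tau^{-1}(t))$.

By the theorem of Hardt \cite[Theorem 9.3.2]{bcr}, the family of pairs $(Y_\tau,Y_\tau\cap E)$ is semialgebraically trivial over some interval $(0,\tau_1]$. Represent $\Gamma_{\tau_1}$ by a compact semialgebraic relative cycle in $Y_{\tau_1}$, and move it by this trivialization. The family of cycles obtained is continuous, so it represents $\Gamma_\tau$. Its multiplicities are constant, and its supports form a semialgebraic family.

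On these cycles $|t-f_\tau|\geq\delta\tau^\sigma$. Hence $y=O(\tau^{-\sigma}|\log\tau|^d)$ by Lemma \ref{log}. In view of \eqref{exp}, this means that $v_c(y)\geq-\sigma$.
\end{proof}

For $f_\tau=f$ the assumption of the lemma holds with $\delta=1/4$. This gives the following statement.

\begin{corollary}\label{one}
If $g=1$, then every $y\in U$ satisfies $v_c(y)\geq-1$ for $c\in\C$, and $v_\infty(y)\geq1$. \qed
\end{corollary}

\subsection{Case of arbitrary $g$}
In general $g\,\omega$ is not a logarithmic form, and the cycles of Lemma \ref{growth} may go to infinity at an unknown rate. We control its periods by differentiating periods of $\omega$ with respect to the coefficients of $f$.

\begin{proposition}\label{any}
Let the support of $g$ lie in $\ell\Delta$, where $\ell\geq1$. Then $v_c(y)\geq-\ell V$ for all $y\in U$ and all $c\in\C\cup\{\infty\}$.
\end{proposition}

\begin{proof}
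By \eqref{per}, it is enough to consider $y=\int_\Gamma h\,\omega/(t-f)$, where $\Gamma\in H$ and $h=z^u$ with $u\in\ell\Delta$. Let $\Delta'$ be the convex hull of $\Delta$ and $u$, and set $V'=V(\Delta',\gamma)$.

The polytope $\Delta'$ is the union of $\Delta$ and of pyramids with apex $u$ over some facets of $\Delta$. The volume of such a pyramid is at most $\ell-1$ times the volume of the pyramid with the same base and with apex at the origin. Hence $\Vol\Delta'\leq\ell\Vol\Delta$. The same is true for all the projections $\pi_I$, so that $V'\leq\ell V$. We will show that $v_c(y)\geq-V'$.

Consider the functions
$$\Phi_\Gamma(t,\eps)=\int_\Gamma\frac{\omega}{t-f-\eps h},\qquad\Gamma\in H.$$
They are holomorphic near $(t,0)$ whenever $t$ is not a bifurcation value of $f$. Lemma \ref{ode}, applied to $f+\eps h$ and $\Delta'$, gives an operator which annihilates $\Phi_\gamma$, and hence all $\Phi_\Gamma$. Write its leading coefficient as $\eps^ap(t,\eps)$, where $p(t,0)\not\equiv0$ and $\deg_tp\leq V'$.

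The roots of $p(\,\cdot\,,\eps)$ are Puiseux series in $\eps$ with ramification index at most $V'$. So those of them which tend to $c$ as $\eps\to0$ satisfy $\tau=O(|\eps|^{1/V'})$. Therefore, for small $\tau_0,\eta_0>0$ we have
$$p(t,\eps)\neq0\qquad\text{if}\quad0<|\tau|\leq\tau_0,\quad|\eps|\leq\eta_0|\tau|^{V'}.$$
We may assume that $f$ has no bifurcation values with $0<|\tau|\leq\tau_0$, and that all $\Phi_\Gamma$ are holomorphic near the set $\tau=\tau_0$, $|\eps|\leq\eta_0\tau_0^{V'}$. Continuing $\Phi_\Gamma$ in $t$ by means of the differential equation, we see that
$$G_\Gamma(\tau,\eta)=\Phi_\Gamma(t,\eta\tau^{V'})$$
is holomorphic for $\tau$ in the universal cover of the punctured disk $0<|\tau|<\tau_0$ and $0<|\eta|<\eta_0$. It is holomorphic at $\eta=0$ as well, because near $\eta=0$ it is the integral over the transported cycle.

A turn around $\tau=0$ replaces $G_\Gamma$ by $G_{M\Gamma}$, where $M$ is the monodromy operator on $H$. Indeed, this is clear for small $\eta$, and so it is true for all $\eta$. Since $M$ does not depend on $\eta$, we obtain an expansion
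\begin{equation}\label{two}
G_\Gamma(\tau,\eta)=\sum_{\alpha,j}\ \sum_{n\in\Z}c_{\alpha,j,n}(\eta)\,\tau^{\alpha+n}(\log\tau)^j ,
\end{equation}
where $\alpha\in[0,1)$ and $j$ run over finite sets, and the $c_{\alpha,j,n}$ are holomorphic for $|\eta|<\eta_0$.

Now fix $\eta\neq0$ and set $f_\tau=f+\eta\tau^{V'}h$. The function $G_\Gamma(\,\cdot\,,\eta)$ is a period of this family, since it is one near $\tau_0$. Apply (A) to the map $(z,\eps)\mapsto(f+\eps h,\eps)$. It shows that for small $\eps\neq0$ the bifurcation values of $f+\eps h$ are among the values of finitely many Puiseux series $w_i(\eps)$. Substitute $\eps=\eta\tau^{V'}$. As $\tau\to0$, the ratio $(w_i-c)/\tau$, or the ratio $w_i/t$ if $c=\infty$, has a limit in $\C\cup\{\infty\}$. This limit can be equal to $1$ only for finitely many $\eta$.

For all other $\eta$ the assumption of Lemma \ref{growth} is satisfied, and so $c_{\alpha,j,n}(\eta)=0$ whenever $\alpha+n<-\sigma$. Hence these coefficients vanish identically. Differentiating \eqref{two} at $\eta=0$ and using the equality
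$$\frac{\partial G_\Gamma}{\partial\eta}(\tau,0)=\tau^{V'}\int_\Gamma\frac{h\,\omega}{(t-f)^2}=-\tau^{V'}\frac{dy}{dt},$$
we obtain $v_c(dy/dt)\geq-V'-\sigma$. Finally, if $v_c(y)<0$, then $v_c(dy/dt)=v_c(y)-\sigma$. Thus $v_c(y)\geq-V'$.
\end{proof}

\section{Gaps in the sequence of coefficients}
Let $V\geq1$ be an integer, and let $a,b\geq0$. Consider a series $F=\sum_{k\geq0}m_kt^{-k-1}$ which converges near infinity and can be continued along any path avoiding some finite set. Suppose that its continuations span a finite-dimensional space $U$, whose elements have the form \eqref{exp} near every point of $\C\cup\{\infty\}$. We will say that $F$ is {\it of type} $(V,a,b)$ if
$$\sum_{c\in\C}\mu_c\leq V,\qquad v_c(y)\geq-1-a,\qquad v_\infty(y)\geq1-b$$
for all $y\in U$ and $c\in\C$. A number $k\geq0$ will be called {\it exceptional} if
$$m_k=m_{k+1}=\dots=m_{k+V-1}=0,$$
while $m_j\neq0$ for some $j>k$.

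\begin{theorem}\label{gaps}
For a series of type $(V,a,b)$ there are at most
$$B=\binom V2+aV+b(V+1)$$
exceptional numbers. In particular, if $m_k=0$ for $k_0\leq k<k_0+V+B$, then $m_k=0$ for all $k\geq k_0$.
\end{theorem}

\begin{proof}
Set $r_0=\dim U$, and observe first that $r_0\leq V+1$. Indeed, let $M_c$ be the monodromy operators of a generating system of simple loops around the finite singular points. The operator $M_c-1$ has rank at most $\mu_c$. The sum of the images of these operators is an invariant subspace, and the quotient of $U$ by it is spanned by $F$.

Take any $j$ maximal intervals $k_i\leq k<n_i$ on which $m_k=0$, such that $m_{n_i}\neq0$ and $n_i-k_i\geq V$. The $i$th interval contains exactly $n_i-k_i+1-V$ exceptional numbers. So we must show that
\begin{equation}\label{goal}
\sum_{i=1}^j(n_i-k_i+1-V)\leq B.
\end{equation}
Set $\rho_i=\sum_{k<k_i}m_kt^{-k-1}$. Then
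$$v_0(\rho_i)\geq-k_i,\qquad v_\infty(F-\rho_i)=n_i+1.$$
Let $\tilde U$ be the span of $U$ and $\rho_1,\dots,\rho_j$, and let $r=\dim\tilde U$. The functions $F-\rho_i$ are linearly independent, since the $n_i$ are distinct. Hence $x=r-j$ satisfies $0\leq x\leq r_0$.

The Wronskian $W$ of a basis of $\tilde U$ is not zero, has moderate growth, and is multiplied by a constant along every loop. So it is a constant times a finite product of powers of the functions $t-c$, and
\begin{equation}\label{fuchs}
\sum_{c\in\C\cup\{\infty\}}v_c(W)=0.
\end{equation}
For any basis $y_1,\dots,y_r$ of $\tilde U$ we have
$$v_c(W)\geq\sum_iv_c(y_i)-\binom r2\quad(c\in\C),\qquad v_\infty(W)\geq\sum_iv_\infty(y_i)+\binom r2 .$$
We now choose a suitable basis at each point.

Let $c\neq0,\infty$. The functions from $\tilde U$ which are holomorphic at $c$ form a subspace of codimension $\mu\leq\mu_c$. This subspace has a basis whose orders at $c$ are at least $0,1,\dots,r-\mu-1$. Completing it by elements of $U$, and using the inequality $\binom r2-\binom{r-\mu}2\leq\mu(r-1)$, we get
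$$v_c(W)\geq\binom{r-\mu}2-\mu(1+a)-\binom r2\geq-\mu_c(r+a).$$

At $c=0$ we choose a basis of $U$ in the same way, and complete it by some of the $\rho_i$. Since $r_0\leq r$, this gives
$$v_0(W)\geq\binom{r_0}2-\mu_0(r+a)-\sum_{i=1}^jk_i-\binom r2 .$$

At infinity we take the $j$ functions $F-\rho_i$ and complete them by $x$ elements of $U$. This gives
$$v_\infty(W)\geq\sum_{i=1}^j(n_i+1)+x(1-b)+\binom r2 .$$

Substituting these estimates into \eqref{fuchs}, we obtain
$$\binom{r_0}2+\sum_{i=1}^j(n_i-k_i+1)+x(1-b)\leq V(j+x+a).$$
Since $x\leq r_0\leq V+1$, the left side of \eqref{goal} is at most
$$x(V-1)-\binom x2+aV+b(V+1).$$
Finally, $x(V-1)-\binom x2=\sum_{i=0}^{x-1}(V-1-i)\leq\binom V2$. This proves \eqref{goal}.

If the last statement of the theorem were false, the numbers $k_0,k_0+1,\dots,k_0+\lfloor B\rfloor$ would all be exceptional, which is impossible.
\end{proof}

\section{Bautin index and constant terms of powers}
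\subsection{Moments in several variables}
We keep the notation of Subsection \ref{def}.

\begin{theorem}\label{main}
Let $f,g$ be Laurent polynomials with supports in $\Delta$ and $\ell\Delta$ respectively, where $\ell\geq1$, and let $V=V(\Delta,\gamma)$. Then the sequence \eqref{mom} has at most $3\ell V^2$ exceptional numbers. If $g=1$, it has at most $\binom V2$ of them. In particular, if $m_k=0$ for $0\leq k<V+3\ell V^2$, then $m_k=0$ for all $k\geq0$.
\end{theorem}

\begin{proof}
By Propositions \ref{mu} and \ref{any}, the series $F$ is of type $(V,\ell V-1,\ell V+1)$. Since $V\geq2$ and $\ell\geq1$, the corresponding number in Theorem \ref{gaps} is
$$B=\binom V2+2\ell V^2+\ell V+1\leq3\ell V^2 .$$
If $g=1$, then $F$ is of type $(V,0,0)$ by Corollary \ref{one}.
\end{proof}

\begin{corollary}
Let $f,g$ be complex polynomials of degree at most $D$ in $d$ variables. If the equality $\int_{[0,1]^d}f^kg\,dx=0$ holds for $0\leq k<4(D+2d+2)^{2d}$, then it holds for all $k\geq0$.
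\end{corollary}

\begin{proof}
Set $z_i=x_i+1$, so that $dx=z_1\cdots z_d\,\omega$. Let $\Delta$ be the simplex given by $u_i\geq-1$ and $\sum u_i\leq D+d$. It contains the supports of $f$ and $z_1\cdots z_d\,g$, and $\Vol(\pi_I\Delta)=(D+2d)^{d-|I|}$. Thus Theorem \ref{main} applies with $\ell=1$ and $V=(D+2d+2)^d$.
\end{proof}

\subsection{The theorem of Duistermaat and van der Kallen}
Suppose that the Newton polytope of $f$ contains the origin. Let $\Delta$ be the smallest face containing the origin, possibly the whole polytope. Denote by $V(f)$ the normalized volume of $\Delta$ with respect to the lattice of integer points of its linear span. It does not exceed the normalized volume of the Newton polytope. If the Newton polytope does not contain the origin, set $V(f)=1$.

\begin{lemma}\label{type}
The series $\sum_{k\geq0}\CT(f^k)\,t^{-k-1}$ is of type $(V(f),0,0)$.
\end{lemma}

\begin{proof}
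If the origin is a vertex of the Newton polytope or lies outside it, the series equals $1/(t-\CT f)$. Otherwise, only the monomials from $\Delta$ contribute to $\CT f^k$. After a monomial change of variables we may therefore assume that $\Delta$ is the Newton polytope and that the origin is its interior point. It remains to apply Proposition \ref{mu} and Corollary \ref{one} to $\gamma=(S^1)^d$.
\end{proof}

\begin{theorem}\label{dvdk}
Let $f$ be a Laurent polynomial in any number of variables whose Newton polytope contains the origin, and let $V=V(f)$. Then there are at most $\binom V2$ numbers $k\geq0$ such that
$$\CT f^k=\CT f^{k+1}=\dots=\CT f^{k+V-1}=0.$$
In particular, any $\binom{V+1}2$ consecutive powers of $f$ include one with non-zero constant term.
\end{theorem}

\begin{proof}
By \cite{dk}, $\CT f^j\neq0$ for infinitely many $j$. So every such $k$ is exceptional, and the statement follows from Lemma \ref{type} and Theorem \ref{gaps}.
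\end{proof}

\noindent{\bf Remark.} Let $w_1,\dots,w_d$ be positive integers, and let
$$f=z_1+\dots+z_d+z_1^{-w_1}\cdots z_d^{-w_d}.$$
Then $V=1+w_1+\dots+w_d$, and $\CT f^k\neq0$ if and only if $V$ divides $k$. Thus, in every dimension, $V-1$ consecutive constant terms may vanish infinitely often, and the first non-zero one may occur as late as $k=V$.
\medskip

Sequences of constant terms also appear in mirror symmetry, as periods of Fano manifolds \cite{cc}. In computations they are usually compared, and their recurrences guessed, from finitely many terms. The next corollary says how many terms give a proof.

\begin{corollary}
\ 

{\rm 1)} Let $f_1,f_2$ be Laurent polynomials, possibly in different numbers of variables, and let $V=V(f_1)+V(f_2)$. If the equality $\CT f_1^k=\CT f_2^k$ holds for $0\leq k<\binom{V+1}2$, then it holds for all $k\geq0$.

{\rm 2)} Let $V=V(f)$, and let $P_0,\dots,P_b$ be polynomials of degree at most $a$. If the equality $\sum_{i=0}^bP_i(k)\CT f^{k+i}=0$ holds for $0\leq k<\binom{V+1}2+aV+b(V+1)$, then it holds for all $k\geq0$.
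\end{corollary}

\begin{proof}
The difference of two series of types $(V_1,0,0)$ and $(V_2,0,0)$ is of type $(V_1+V_2,0,0)$. So the first statement follows from Theorem \ref{gaps}.

In the second case, let $F$ be the series from Lemma \ref{type}. The generating function of the left side of the equality is
$$\sum_{i=0}^bP_i(-t\partial_t-1)(t^iF)-q(t),$$
where $q$ is a polynomial of degree less than $b$. The operator applied to $F$ preserves holomorphy at finite points. It lowers $v_c$ by at most $a$ for $c\in\C$, and lowers $v_\infty$ by at most $b$. Hence this series is of type $(V,a,b)$.
\end{proof}

\subsection{Laurent polynomial moment problem}
For $d=1$ the exponents can be computed directly, and this gives a better bound than Theorem \ref{main}.

\begin{theorem}
Let $L=c_{-m}z^{-m}+\dots+c_nz^n$, where $m,n\geq1$ and $c_{-m}c_n\neq0$, and set $N=m+n$. Let $M$ be a Laurent polynomial with support in $[-\ell m,\ell n]$, where $\ell$ is a positive integer. If the equality
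$$\int_{S^1}L^k\,dM=0$$
holds for $\binom{N+1}2+\ell(N+1)$ consecutive values of $k\geq0$, then it holds for all $k\geq0$.
\end{theorem}

\begin{proof}
Here $g=zM'$ and $V=N$. By the residue theorem, every $y\in U$ is a linear combination of the functions $M'(z_i)/L'(z_i)$, where $z_i(t)$ are the branches of $L^{-1}$, and of the residue of $M'/(t-L)$ at zero. This residue is a polynomial in $t$ of degree at most $\ell-1$.

As $t\to c\in\C$, each $z_i$ tends to a point of $\C^*$, so that $v_c(y)\geq-1$. As $t\to\infty$, we have $g(z_i)=O(|t|^\ell)$, while $z_iL'(z_i)/t$ has a non-zero limit, so that $v_\infty(y)\geq1-\ell$. Thus $F$ is of type $(N,0,\ell)$, and by Theorem \ref{gaps} all moments with large $k$ vanish. It is proved in \cite[\S3]{pa} that for such $L$ this forces all moments to vanish.
\end{proof}

\noindent{\bf Remark.} The term $\ell(N+1)$ is close to optimal. If the monodromy group of $L$ is doubly transitive, then all moments vanish only when $M$ is a polynomial in $L$ \cite[\S6]{pa}. Such $M$ form a subspace of dimension $\ell+1$ in a space of dimension $\ell N+1$. So at least $\ell(N-1)$ moments are needed.

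\section{Case of a pole of order at most two}
In this section we show that, when one of the poles of $f$ has order at most two, the number $k=1$ is never exceptional. We will use the following form of the theorem of Fatou (see \cite[\S10]{mi}). Let $R$ be a rational function of degree at least two such that $R(0)=0$ and $R'(0)=-1$, and write
$$R(R(z))=z+cz^{\nu+1}+\dots,\qquad c\neq0.$$
Then the $\nu$ immediate parabolic basins at zero form $\nu/2$ disjoint cycles under $R$, and each cycle contains a critical point of $R$. The orbits of the points of these basins converge to zero without reaching it.

\begin{theorem}
Let $f=c_{-m}z^{-m}+\dots+c_nz^n$, where $m,n\geq1$ and $c_{-m}c_n\neq0$. If $\min(m,n)\leq2$, then $\CT f^k\neq0$ for some $k$ with $1\leq k\leq m+n$.
\end{theorem}

\begin{proof}
Replacing $z$ by $1/z$ and multiplying $f$ by a constant if necessary, we may assume that $m\leq2$ and $c_{-m}=1$. Then $p(z)=z^mf(z)$ is a polynomial of degree $N=m+n$ with $p(0)=1$.

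For small $s$ the polynomial $z^m-sp(z)$ has $m$ roots $z_1,\dots,z_m$ near zero, and
$$1-sf(z)=B(z)\prod_{i=1}^m\Big(1-\frac{z_i}z\Big),$$
where the polynomial $B$ has no zeros in the closed unit disk. Averaging the logarithm of this equality over the unit circle, we get $\log B(0)=-\sum_{k\geq1}\CT(f^k)s^k/k$. On the other hand, $(-1)^mz_1\cdots z_mB(0)=-s$. Assume now that $\CT f^k=0$ for $1\leq k\leq N$. Then
\begin{equation}\label{prod}
z_1\cdots z_m=(-1)^{m-1}s\,\big(1+O(s^{N+1})\big).
\end{equation}

If $m=1$, then $p(z_1)=z_1/s=1+O(z_1^{N+1})$. This is impossible, since $p-1$ is a non-zero polynomial of degree $N$.

Let $m=2$. Denote by $\iota(z)=-z+\dots$ the local involution which preserves the function $s=z^2/p(z)$, so that it interchanges $z_1$ and $z_2$. Set
$$R(z)=-\frac z{p(z)}.$$
By \eqref{prod}, we have $\iota(z)=R(z)\big(1+O(z^{2N+2})\big)$. Since $\iota(\iota(z))=z$, it follows that
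$$R(R(z))=z+O(z^{2N+3}).$$
The function $R$ has degree $N\geq3$, and $R'(0)=-1$. So, by the theorem of Fatou, at least $N+1$ distinct critical points of $R$ lie in the parabolic basins at zero. The point $\infty$ is not one of them, since $R(\infty)=0$. However, every finite critical point of $R$ is a root of the polynomial $p-zp'$, which has degree $N$. This contradiction proves the theorem.
\end{proof}

\noindent{\bf Remark.} The example $z^{-m}+z^n$ with coprime $m,n$ shows that the bound $m+n$ cannot be lowered. For $m\geq3$, equality \eqref{prod} no longer expresses one small root rationally through another, and the argument stops working. In that case Theorem \ref{dvdk} gives the bound $\binom{m+n+1}2$.

\begin{thebibliography}{99}

\bibitem{as} A. Adolphson, S. Sperber, {\it Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989), 367--406.

\bibitem{bb} D. Batenkov, G. Binyamini, {\it Uniform upper bounds for the cyclicity of the zero solution of the Abel differential equation}, J. Differential Equations 259 (2015), 5769--5781.

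\bibitem{bebe} D. Bertrand, F. Beukers, {\it \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 181--192.

\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy, {\it Real algebraic geometry}, Springer, 1998.

\bibitem{bry} M. Briskin, N. Roytvarf, Y. Yomdin, {\it Center conditions at infinity for Abel differential equations}, Ann. of Math. 172 (2010), 437--483.

\bibitem{cc} T. Coates, A. Corti, S. Galkin, V. Golyshev, A. Kasprzyk, {\it Mirror symmetry and Fano manifolds}, European Congress of Mathematics (Krak\'ow, 2012), EMS, 2013, 285--300.

\bibitem{de} P. Deligne, {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{dk} J. J. Duistermaat, W. van der Kallen, {\it Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998), 221--231.

\bibitem{esv} D. Erman, G. G. Smith, A. V\'arilly-Alvarado, {\it Laurent polynomials and Eulerian numbers}, J. Combin. Theory Ser. A 118 (2011), 396--402.

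\bibitem{ka} N. Katz, {\it Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{ks} D. Khavinson, G. \'Swi\c{a}tek, {\it On the number of zeros of certain harmonic polynomials}, Proc. Amer. Math. Soc. 131 (2003), 409--414.

\bibitem{kis} V. Kisunko, {\it Cauchy type integrals and a $D$-moment problem}, C. R. Math. Acad. Sci. Soc. R. Can. 29 (2007), 115--122.

\bibitem{ko} A. G. Kouchnirenko, {\it Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976), 1--31.

\bibitem{lo} C. D. Long, {\it Counterexamples to the $xz$-conjecture and the Mathieu conjecture for $SU(2)$}, arXiv:2607.19012.

\bibitem{ma} B. Malgrange, {\it Sur les points singuliers des \'equations diff\'erentielles}, Enseign. Math. 20 (1974), 147--176.

\bibitem{mat} O. Mathieu, {\it Some conjectures about invariant theory and their applications}, Alg\`ebre non commutative, groupes quantiques et invariants (Reims, 1995), Soc. Math. France, 1997, 263--279.

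\bibitem{mi} J. Milnor, {\it Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem{pa} F. Pakovich, {\it On rational functions orthogonal to all powers of a given rational function on a curve}, arXiv:0910.2105.

\bibitem{pm} F. Pakovich, M. Muzychuk, {\it Solution of the polynomial moment problem}, Proc. Lond. Math. Soc. 99 (2009), 633--657.

\bibitem{pr} M. Passare, H. Rullg\aa rd, {\it Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

\bibitem{ve} J.-L. Verdier, {\it Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976), 295--312.

\bibitem{wi} M. Wilson, {\it A face-isolation proof of the two-variable Gaussian Moments Conjecture}, arXiv:2607.23887.

\end{thebibliography}

\end{document}
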